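# Recurrent locally compact groups have at most quadratic growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Guivarc'h–Keane conjecture: a locally compact second countable group carries an adapted recurrent random walk if and only if it has at most quadratic growth. No linearity is assumed of the group, and no absolute continuity, symmetry or moment condition is assumed of the walk. More generally, we show that on any space with an invariant Radon measure, an adapted walk is never more recurrent than a symmetric walk with finite second moment. The main tool is a transport theorem for dense subgroups.

## 1. Introduction

Throughout, $G$ is a locally compact second countable group with left Haar measure $m_G$. A probability measure $\mu$ on $G$ is *adapted* if its support generates a dense subgroup. Put $Z_n=Y_n\cdots Y_1$, where the $Y_i$ are independent with law $\mu$. We call $\mu$ *recurrent* if almost surely $Z_n$ visits every neighbourhood of $e$ infinitely often. Otherwise $\sum_k\mu^k(K)<\infty$ for every compact $K$ [Re, Ch. 3]. The group is *recurrent* if it carries an adapted recurrent measure.

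Define
$$d(G)=\sup_W\ \limsup_{n\to\infty}\frac{\log m_G(W^n)}{\log n},$$
where $W$ runs over the compact symmetric neighbourhoods of $e$. If the limsup is finite, then it is an integer $d$ and $m_G(W^n)\asymp n^d$ ([Gu], [Lo]; see [Br]). So $d(G)\le2$ means exactly that $G$ has *at most quadratic growth*: $m_G(W^n)=O(n^2)$ for every $W$.

### Previous results

In 1977 Guivarc'h and Keane [GK] conjectured that $G$ is recurrent if and only if it has at most quadratic growth. The "if" direction is known. The "only if" direction was proved for:

- compactly generated nilpotent groups ([GK], see also [GKR]);
- connected groups (Baldi [Ba]);
- finitely generated groups (Varopoulos, using Gromov's theorem; see [VSC], and [Wo] for quasi-transitive graphs);
- $p$-adic Lie groups and totally disconnected groups of polynomial growth (Raja [Ra]).

The most general results I know are those of Guivarc'h and Raja [GR]. Their main theorem proves the conjecture for closed subgroups of finite products of linear groups over local fields. They also treat real Lie groups, groups of polynomial growth, and arbitrary groups when the recurrent measure is *spread out* (some convolution power is nonsingular). For a general recurrent group they show that all closed subgroups are unimodular. Characterising the totally disconnected groups with that property is posed as a problem in [CM]. To my knowledge the conjecture has remained open, even for totally disconnected groups.

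### New results

**Theorem A.** *A locally compact second countable group $G$ is recurrent if and only if it has at most quadratic growth. Moreover, for every adapted probability measure $\mu$ and every compact $K\subset G$,*
$$\sum_{k=0}^n\mu^k(K)=\begin{cases}O(\sqrt n)&\text{if } d(G)=1,\\ O(\log n)&\text{if } d(G)=2,\\ O(1)&\text{if } d(G)>2.\end{cases}$$

These orders are attained on $\mathbb Z$, $\mathbb Z^2$ and $\mathbb Z^3$. By [GR, §4], a compactly generated group of at most quadratic growth is, up to finite index and modulo a compact normal subgroup, a closed subgroup of the motion group of the plane. Hence **the entire main theorem of [GR] holds without its linearity hypothesis**.

Theorem A follows from a result on arbitrary actions. By a *$G$-space* we mean a locally compact second countable space $X$ with a continuous $G$-action and an invariant Radon measure $m$. For a relatively compact open set $A\subset X$, put
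$$\operatorname{Cap}_\mu(A)=\int_A\mathbb P(Z_kx\notin A\text{ for all }k\ge1)\,dm(x),\qquad 
\operatorname{Occ}_\mu(A,n)=\sum_{k=0}^n\int_A\mathbb P(Z_kx\in A)\,dm(x).$$
We call $\mu$ *recurrent on $X$* if $\operatorname{Cap}_\mu(A)=0$ for all such $A$. This is "property $R$" of [GR].

A probability measure $\nu$ has *finite second moment* if $\int|g|_K^2\,d\nu(g)<\infty$ for some compact symmetric set $K\ni e$, where $|g|_K=\inf\{n:g\in K^n\}\in[0,\infty]$. Every compactly supported measure has this property.

**Theorem B.** *Let $\mu$ be any adapted probability measure on $G$, and let $\nu$ be a symmetric probability measure with finite second moment. There are a compact set $Q\subset G$ and a constant $C$ such that, for every $G$-space $X$, every relatively compact open $A\subset X$ and every $n\ge1$,*
$$\operatorname{Cap}_\nu(A)\le C\operatorname{Cap}_\mu(QA),\qquad \operatorname{Occ}_\mu(A,n)\le C\operatorname{Occ}_\nu(QA,n).$$

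**Corollary C.** *For a $G$-space $X$ the following are equivalent.*

1. *Some adapted probability measure is recurrent on $X$.*
2. *Every symmetric probability measure with finite second moment is recurrent on $X$.*
3. *For every compact $K\subset G$, relatively compact open $A\subset X$ and $\varepsilon>0$, there is $f\in L^2(X,m)$ with $f=1$ on $A$ and $\|f(g^{-1}\cdot)-f\|_2\le\varepsilon$ for all $g\in K$.*

*If $G$ is a connected unimodular Lie group with a right-invariant Riemannian metric, and $X=G/\Delta$ with $\Delta$ discrete, these conditions hold if and only if Brownian motion on $X$ is recurrent.*

For comparison, Prohaska [Pr] proved recurrence of adapted, symmetric, compactly supported, spread out walks on spaces $G/\Delta$ of at most quadratic growth. For simple Lie groups of rank one, Bénard [Be] proved that a Zariski dense walk with finite first moment is recurrent on such a quotient exactly when the geodesic flow is.

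Comparing Dirichlet forms to compare recurrence goes back to Baldi, Lohoué and Peyrière [BLP]. The obstacle here is that the Dirichlet form of a singular measure need not dominate that of an absolutely continuous one. We show that it does dominate it after one averaging operation. The averaging is supplied by the following theorem.

**Theorem D.** *Let $\Gamma$ be a countable dense subgroup of $G$. There is a compactly supported probability measure $\psi$ on $G$ with the following property. For every compact $K\subset G$ there are a finite set $S\subset\Gamma$ and a constant $C$ such that*
$$\Big|\int f(gx)\,d\psi(x)-\int f\,d\psi\Big|\le C\max_{s\in S}\ \sup_{x\in G}|f(xs)-f(x)|$$
*for all $g\in K$ and all bounded continuous $f:G\to\mathbb R$.*

No Diophantine or spectral gap hypothesis on $\Gamma$ is needed. Sections 2–5 prove Theorem D, Section 6 proves Theorem B and Corollary C, and Section 7 proves Theorem A. Of the known cases of the conjecture, we use only that of measures with a continuous density.

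## 2. Transport along a dense subgroup

Let $\Gamma\le G$ be countable and dense. Let $\mathcal P_c(G)$ be the set of compactly supported probability measures on $G$. Write $g\alpha=\delta_g*\alpha$ and $\alpha g=\alpha*\delta_g$. For finite $S\subset\Gamma$ and $\alpha,\beta\in\mathcal P_c(G)$, put
$$\mathcal F_S=\{f\in C_b(G,\mathbb R):|f(xs)-f(x)|\le1\text{ for all }x\in G,\ s\in S\},$$
$$D_S(\alpha,\beta)=\sup_{f\in\mathcal F_S}|\alpha(f)-\beta(f)|\in[0,\infty].$$
This Kantorovich-type distance satisfies the triangle inequality and decreases as $S$ grows. Write $\alpha\sim\beta$ if $D_S(\alpha,\beta)<\infty$ for some $S$. This is an equivalence relation.

If $f\in\mathcal F_S$ and $\eta\in\mathcal P_c(G)$, then $x\mapsto\int f(yx)\,d\eta(y)$ lies in $\mathcal F_S$. Therefore
$$D_S(\eta*\alpha,\eta*\beta)\le D_S(\alpha,\beta).\tag{2.1}$$
In particular, $G$ acts on equivalence classes by left translation. Directly from the definition,
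$$\alpha\gamma\sim\alpha\qquad(\gamma\in\Gamma).\tag{2.2}$$
If $N$ is a closed subgroup, then measures on $N$ that are equivalent for $(N,\Gamma\cap N)$ are also equivalent for $(G,\Gamma)$, by restriction of test functions.

**Lemma 1.** *Let $H\le G$ be closed, and let $\psi\in\mathcal P_c(G)$ satisfy $h\psi\sim\psi$ for all $h\in H$.*

*(a) For each compact $K\subset H$ there is $S$ with $\sup_{h\in K}D_S(h\psi,\psi)<\infty$.*

*(b) If $\alpha,\beta\in\mathcal P_c(G)$ have the same image in $G/H$, then $\alpha*\psi\sim\beta*\psi$.*

*Proof.* (a) Exhaust $\Gamma$ by increasing finite sets $S_n$. The sets $E_n=\{h\in H:D_{S_n}(h\psi,\psi)\le n\}$ cover $H$. They are closed, since a supremum of continuous functions is lower semicontinuous. By Baire's theorem some $E_n$ has nonempty interior in $H$. So $K\subset h_1E_n\cup\dots\cup h_rE_n$ for some $h_i\in H$. Choose $S\supset S_n$ such that every $D_S(h_i\psi,\psi)$ is finite. For $h\in E_n$, (2.1) gives
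$$D_S(h_ih\psi,\psi)\le n+D_S(h_i\psi,\psi).$$

(b) Disintegrating over $G/H$ gives random elements $x,y$ with laws $\alpha,\beta$ and $xH=yH$ almost surely. Then $x^{-1}y$ lies in a fixed compact set $K\subset H$. Take $S$ from (a). By (2.1), $D_S(x\psi,y\psi)\le\sup_{h\in K}D_S(\psi,h\psi)$. Now test against $f\in\mathcal F_S$ and take expectations. ∎

By Lemma 1(a) and scaling of $f$, Theorem D reduces to the following statement:
$$\text{there is }\psi\in\mathcal P_c(G)\text{ such that }g\psi\sim\psi\text{ for all }g\in G.\tag{$*$}$$

The totally disconnected case illustrates the idea. Write $m_U$ for the Haar probability measure of a compact subgroup $U$. If $V\le U$ are compact and open, then $U$ is a finite union of cosets $V\gamma$ with $\gamma\in\Gamma$. Hence $m_U\sim m_V$ by (2.2). So all compact open subgroups define the same class. This class is fixed by $U$. It is also fixed by $\Gamma$, since $\gamma m_U\sim m_{\gamma U\gamma^{-1}}$. It is therefore fixed by $G=\Gamma U$.

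## 3. Perfect Lie groups

In this section $L$ is a connected Lie group of dimension $p\ge1$ whose Lie algebra satisfies $[\mathfrak l,\mathfrak l]=\mathfrak l$. The subgroup $\Lambda\le L$ is countable and dense.

The group $L$ is unimodular, because the differential of its modular function vanishes on $[\mathfrak l,\mathfrak l]$. Fix a right-invariant Riemannian distance. Put $|x|=\operatorname{dist}(x,e)$ and $B(r)=\{x:|x|\le r\}$. These balls are compact, and
$$\operatorname{dist}(x,y)=|xy^{-1}|,\qquad |x^{-1}|=|x|,\qquad |xy|\le|x|+|y|.$$

The next lemma is the Solovay–Kitaev theorem (see [DN]); we include the standard proof. Its use for estimates on smooth functions is known for compact groups (see [Do], [De]).

**Lemma 2.** *For each $R\ge1$ there are a finite symmetric set $S\subset\Lambda$ and constants $C,\kappa$ with the following property. For $0<\delta\le1/2$, every $x\in B(R)$ is within distance $\delta$ of a word in $S$ of length at most $C(\log(1/\delta))^\kappa$.*

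*Proof.* Call a set an *$\varepsilon$-net* if every point of $B(R)$ is within distance $\varepsilon$ of one of its elements. We claim that there is $\varepsilon_0\in(0,1)$ such that, whenever $\varepsilon\le\varepsilon_0$ and $T\ni e$ is a finite symmetric $\varepsilon$-net, the set $T^{4p+1}$ is an $\varepsilon^{4/3}$-net.

Choose $X_i,X_i'\in\mathfrak l$, for $1\le i\le p$, such that the brackets $[X_i,X_i']$ form a basis. Given $x\in B(R)$, choose $t\in T$ with $|xt^{-1}|\le\varepsilon$. Write $\log(xt^{-1})=\sum_ic_i[X_i,X'_i]$, so that $c_i=O(\varepsilon)$. Choose $y_i,z_i\in T$ within distance $\varepsilon$ of
$$\exp\big(\operatorname{sgn}(c_i)|c_i|^{1/2}X_i\big)\quad\text{and}\quad\exp\big(|c_i|^{1/2}X'_i\big),$$
respectively. The Campbell–Hausdorff formula gives
$$\log(y_iz_iy_i^{-1}z_i^{-1})=c_i[X_i,X_i']+O(\varepsilon^{3/2}).$$
The product $w\in T^{4p}$ of these commutators thus satisfies $\log w=\log(xt^{-1})+O(\varepsilon^{3/2})$. Hence $\operatorname{dist}(x,wt)=O(\varepsilon^{3/2})$. The implied constants are independent of $T$ and $x$, so the claim follows.

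By density, $\Lambda$ contains a finite symmetric $\varepsilon_0$-net $S\ni e$. Iterating the claim, the words of length $(4p+1)^j$ form an $\varepsilon_0^{(4/3)^j}$-net. This proves the lemma. ∎

**Lemma 3.** *Any two probability measures on $L$ with smooth compactly supported densities are equivalent for $(L,\Lambda)$.*

*Proof.* Let $\phi$ be the difference of the two densities. Then $\int\phi=0$, $\|\phi\|_1\le 2$, and $\operatorname{supp}\phi\subset B(R)$ for some $R\ge1$. Take $S$ and $\kappa$ from Lemma 2 for the radius $R+2$. We bound $|\int f\phi|$ uniformly over $f\in\mathcal F_S$. The constants $C_i$ below do not depend on $f$, $k$ or $n$.

For $k\ge1$, let $\rho_k$ be the probability density proportional to $\max(2^{-k}-|y|,0)$. Balls of radius $r\le1$ have volume comparable to $r^p$, and $\big||yg|-|y|\big|\le|g|$. So for some $C_0\ge1$,
$$\|\rho_k(\cdot\,g)-\rho_k\|_1\le C_02^k|g|\qquad(|g|\le2^{-k}).\tag{3.1}$$
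Smoothness of $\phi$ gives
$$\|\phi-\rho_k*\phi\|_1\le C_12^{-k}.\tag{3.2}$$

Fix $n\ge1$ and $f\in\mathcal F_S$. Define, by downward induction,
$$f_{n+1}=f,\qquad f_k(x)=\int f_{k+1}(yx)\rho_k(y)\,dy\quad(1\le k\le n).$$
All the $f_k$ lie in $\mathcal F_S$. Put $R_1=R$ and $R_{k+1}=R_k+2^{1-k}$, so that $R_k\le R+2$. Put
$$a_k=\sup_{x\in B(R_k)}|f_k(x)-f_k(e)|.$$

Let $k\le n$ and $x\in B(R_k)$. By Lemma 2 there is a word $\lambda$ in $S$, of length at most $C_2k^\kappa$, with $|x\lambda^{-1}|\le2^{-k}/(2C_0)$. Since $f_k\in\mathcal F_S$, we have $|f_k(\lambda)-f_k(e)|\le C_2k^\kappa$. By unimodularity,
$$f_k(x)-f_k(\lambda)=\int\big(f_{k+1}(z)-f_{k+1}(e)\big)\big(\rho_k(zx^{-1})-\rho_k(z\lambda^{-1})\big)\,dz.$$
The second factor is supported in $B(R_{k+1})$, and by (3.1) its $L^1$ norm is at most $1/2$. Consequently
$$a_k\le C_2k^\kappa+\tfrac12a_{k+1}.$$
Since $a_{n+1}\le2\|f\|_\infty$, iteration yields
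$$a_k\le C_3k^\kappa+2^{k-n}\|f\|_\infty\qquad(1\le k\le n+1).\tag{3.3}$$

Now $\int f_k\phi=\int f_{k+1}\,(\rho_k*\phi)$, so
$$\int f\phi=\int f_1\phi+\sum_{k=1}^n\int f_{k+1}\,(\phi-\rho_k*\phi).$$
Each function $\phi-\rho_k*\phi$ has integral zero and is supported in $B(R_{k+1})$. By (3.2) and (3.3),
$$\Big|\int f\phi\Big|\le2a_1+C_1\sum_{k=1}^n2^{-k}a_{k+1}\le C_4\big(1+n2^{-n}\|f\|_\infty\big).$$
Letting $n\to\infty$ gives $|\int f\phi|\le C_4$. ∎

## 4. Simply connected Lie groups

To pass to disconnected groups we need an invariant class that is also natural under automorphisms.

**Proposition 4.** *To each connected, simply connected Lie group $L$ and each countable dense subgroup $\Lambda$ one can assign a nonempty set $\mathcal S(L,\Lambda)\subset\mathcal P_c(L)$ with the following properties.*

*(a) If $\theta\in\operatorname{Aut}(L)$ and $\theta(\Lambda)\subset\Lambda'$, then $\theta_*\mathcal S(L,\Lambda)\subset\mathcal S(L,\Lambda')$.*

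*(b) Any two members of $\mathcal S(L,\Lambda)$ are equivalent for $(L,\Lambda)$.*

*(c) $g\sigma\sim\sigma$ for all $g\in L$ and $\sigma\in\mathcal S(L,\Lambda)$.*

*Proof.* We use induction on $\dim L$. For the trivial group take $\{\delta_e\}$. If $\mathfrak l$ is nonzero and perfect, take all probability measures with smooth compactly supported density. Then (a) is clear, and (b) and (c) follow from Lemma 3.

Otherwise put $N=[L,L]$. Since $L$ is simply connected, $N$ is closed, connected and simply connected, and $L/N\cong\mathbb R^r$ with $r\ge1$. The group $\Lambda\cap N$ contains $[\Lambda,\Lambda]$, so it is dense in $N$.

Call $\alpha\in\mathcal P_c(L)$ *admissible* if there is a closed subgroup $H$ such that

- $N\subset H\subset\Lambda N$;
- the abelian group $L/H$ is compact;
- the image of $\alpha$ in $L/H$ is its Haar probability measure.

Admissible measures exist. Indeed, the dense image of $\Lambda$ in $\mathbb R^r$ contains a basis. Let $H$ be the preimage of the lattice spanned by this basis. Lift the basis to $X_1,\dots,X_r\in\mathfrak l$, and let $\alpha$ be the law of $\exp(\sum t_iX_i)$ with $t$ uniform in $[0,1]^r$.

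Define
$$\mathcal S(L,\Lambda)=\{\alpha*\beta:\ \alpha\text{ admissible},\ \beta\in\mathcal S(N,\Lambda\cap N)\}.$$
An automorphism $\theta$ as in (a) preserves $N$ and sends $\Lambda$-admissible measures to $\Lambda'$-admissible ones. So (a) follows by induction.

Let $\beta\in\mathcal S(N,\Lambda\cap N)$ and $\lambda\in\Lambda$. Conjugation by $\lambda$ preserves $\Lambda\cap N$. By (2.2), and by (a) and (b) for $N$,
$$\lambda\beta\sim\lambda\beta\lambda^{-1}\sim\beta.$$
Together with (c) for $N$, this shows that $\Lambda N$ fixes the class of $\beta$. Thus Lemma 1(b) applies to $\beta$ and any subgroup $H$ as above.

If $\alpha$ is admissible with subgroup $H$, then $g\alpha$ and $\alpha$ have the same image in $L/H$. Hence $g\alpha*\beta\sim\alpha*\beta$, which is (c).

Finally, let $\alpha'*\beta'$ be a second member of $\mathcal S(L,\Lambda)$, with subgroup $H'$. The measure $\alpha*\alpha'$ projects to Haar measure on both $L/H$ and $L/H'$. Therefore
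$$\alpha*\beta\ \sim\ (\alpha*\alpha')*\beta\ \sim\ \alpha'*\beta\ \sim\ \alpha'*\beta'.$$
The last step uses (2.1) and (b) for $N$. This proves (b). ∎

## 5. Proof of Theorem D

We prove $(*)$. Let $G^0$ be the identity component of $G$. We use two classical facts ([MZ], [Iw]):

- $G$ has an open subgroup $O$ with a compact normal subgroup $U\trianglelefteq O$ such that $O/U$ is a connected Lie group.
- $G^0$ has a largest compact normal subgroup $M$, and $G^0/M$ is a Lie group.

The remaining difficulty is that $\Gamma\cap G^0$ need not be dense in $G^0$.

**Step 1: we may assume $M=\{e\}$.** The group $M$ is characteristic in $G^0$, hence normal in $G$. Suppose $\bar\psi$ satisfies $(*)$ for $G/M$ and the image of $\Gamma$. Put $\bar f(xM)=\int f(xw)\,dm_M(w)$, and define $\psi\in\mathcal P_c(G)$ by $\psi(f)=\bar\psi(\bar f)$. Since $m_M$ is invariant under conjugation, $f\in\mathcal F_S$ implies $\bar f\in\mathcal F_{\bar S}$. Thus $D_S(g\psi,\psi)\le D_{\bar S}(\bar g\bar\psi,\bar\psi)$, and $\psi$ satisfies $(*)$.

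From now on, $G^0$ is a Lie group with no nontrivial compact normal subgroup.

**Step 2: a commensurability class of compact subgroups.** Let $\mathcal U$ be the set of compact subgroups $U\le G$ that are normalised by $G^0$ and for which $O_U:=G^0U$ is open.

This set is nonempty. For $O$ and $U$ as in the first fact above, $O/G^0U$ is both connected and totally disconnected, so $O=G^0U$.

If $U\in\mathcal U$, then $U\cap G^0$ is a compact normal subgroup of $G^0$, hence trivial. Both $U$ and $G^0$ are normal in $O_U$. So $O_U=G^0\times U$, and this is a topological product by the open mapping theorem. In particular, $\mathcal U$ is closed under passing to open subgroups. It is also closed under conjugation.

Let $U,U'\in\mathcal U$. The group $U'\cap O_U$ is compact, is open in $U'$, and commutes with $G^0$. Its projection to the first factor of $G^0\times U$ is a compact normal subgroup of $G^0$, hence trivial. Thus $U\cap U'=U'\cap O_U$ is open in $U'$. By symmetry it is also open in $U$.

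**Step 3: a class $\xi_U$ for each $U\in\mathcal U$.** Let $q:L\to G^0$ be the universal cover, and put
$$\Lambda_U=q^{-1}(G^0\cap\Gamma U).$$
The set $G^0\cap\Gamma U$ is the projection to $G^0$ of the dense subgroup $\Gamma\cap O_U$ of $G^0\times U$. So $\Lambda_U$ is a countable dense subgroup of $L$. For $\sigma\in\mathcal P_c(L)$ define
$$\Psi_U(\sigma)=(q_*\sigma)*m_U.$$

We claim that $\Psi_U$ sends measures equivalent for $(L,\Lambda_U)$ to measures equivalent for $(G,\Gamma)$. Given a finite set $T\subset\Lambda_U$, choose for each $\lambda\in T$ an element $s_\lambda\in\Gamma\cap q(\lambda)U$, and let $S=\{s_\lambda:\lambda\in T\}$. For $f\in\mathcal F_S$, put $\tilde f(x)=\int f(q(x)u)\,dm_U(u)$. Since $q(\lambda)m_U=m_Us_\lambda$,
$$\tilde f(x\lambda)=\int f(q(x)us_\lambda)\,dm_U(u).$$
Hence $\tilde f\in\mathcal F_T$. Also $\Psi_U(\sigma)(f)=\sigma(\tilde f)$, and the claim follows.

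By Proposition 4(b), the measures $\Psi_U(\sigma)$ with $\sigma\in\mathcal S(L,\Lambda_U)$ all lie in one equivalence class. Call it $\xi_U$. It is fixed by $G^0$, by Proposition 4(c). It is fixed by $U$, since $U$ commutes with $G^0$. So
$$g\,\xi_U=\xi_U\qquad(g\in O_U).\tag{5.1}$$

Let $\gamma\in\Gamma$ and $U'=\gamma U\gamma^{-1}$. Conjugation by $\gamma$ on $G^0$ lifts to an automorphism $\theta$ of $L$ with $\theta(\Lambda_U)=\Lambda_{U'}$. By (2.2),
$$\gamma\Psi_U(\sigma)\sim\gamma\Psi_U(\sigma)\gamma^{-1}=\Psi_{U'}(\theta_*\sigma).$$
Proposition 4(a) now gives
$$\gamma\,\xi_U=\xi_{\gamma U\gamma^{-1}}\qquad(\gamma\in\Gamma).\tag{5.2}$$

**Step 4: $\xi_U$ does not depend on $U$.** First let $V$ be an open normal subgroup of $U\in\mathcal U$. Then $V$ is normal in $O_U$. By (5.2) and (5.1), $\xi_V$ is fixed by $\Gamma\cap O_U$ and by $O_V$. The first group is dense in $O_U$ and the second is open, so their product is $O_U$. In particular, $U$ fixes $\xi_V$.

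Take $\sigma\in\mathcal S(L,\Lambda_V)$. Since $\Lambda_V\subset\Lambda_U$, Proposition 4(a) gives $\sigma\in\mathcal S(L,\Lambda_U)$. Lemma 1(b), with $H=U$, $\alpha=m_U$ and $\beta=\delta_e$, gives
$$\Psi_U(\sigma)=m_U*\Psi_V(\sigma)\sim\Psi_V(\sigma).$$
So $\xi_U=\xi_V$. For an arbitrary open subgroup $V\le U$, the same equality follows by comparing both groups with the normal core of $V$ in $U$. By Step 2, we conclude that $\xi_U=\xi_{U\cap U'}=\xi_{U'}$ for all $U,U'\in\mathcal U$.

By (5.1) and (5.2), this common class is fixed by $\Gamma O_U=G$. This proves $(*)$, and with it Theorem D. ∎

## 6. Comparison of random walks

### An energy inequality

By a *representation* we mean a strongly continuous orthogonal representation $\pi$ of $G$ on a real Hilbert space. Put
$$\pi(\psi)v=\int\pi(g)v\,d\psi(g),\qquad\mathcal E_\mu(v)=\frac12\int\|\pi(g)v-v\|^2\,d\mu(g).$$

**Proposition 5.** *Let $\mu$ be adapted and let $K\subset G$ be compact. There are a compact symmetric set $Q\ni e$ and a constant $C$ with the following property. For every representation $\pi$ and every vector $v$, there is a probability measure $\psi$ on $Q$ such that $w=\pi(\psi)v$ satisfies*
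$$\sup_{g\in K}\|\pi(g)w-w\|^2\le C\,\mathcal E_\mu(v).$$

*Proof.* Suppose not. Choose increasing compact symmetric sets $Q_n\ni e$ whose interiors cover $G$. Then there are $\pi_n$ and $v_n$ such that, for every probability measure $\psi$ on $Q_n$,
$$\sup_{g\in K}\|\pi_n(g)\pi_n(\psi)v_n-\pi_n(\psi)v_n\|^2>n\,\mathcal E_\mu(v_n).\tag{6.1}$$
If $\mathcal E_\mu(v_n)=0$, then $v_n$ is invariant because $\mu$ is adapted, and this contradicts (6.1). So we may normalise $\mathcal E_\mu(v_n)=1$.

Let $s_1,s_2,\dots$ be independent with law $\mu$. By Fatou's lemma,
$$\mathbb E\Big[\liminf_n\sum_{j\ge1}2^{-j}\|\pi_n(s_j)v_n-v_n\|^2\Big]\le2.$$
Almost surely $\{s_j\}$ is dense in $\operatorname{supp}\mu$. Fix an outcome for which this holds and the liminf is finite. The $s_j$ generate a countable dense subgroup $\Gamma$. Along a subsequence of $n$, the quantity $\|\pi_n(s)v_n-v_n\|$ is bounded for each $s=s_j$. By the triangle inequality it is bounded for each $s\in\Gamma$.

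Take $\psi$, $S$ and $C$ from Theorem D for this $\Gamma$ and for $K$. Apply that theorem to $f(x)=\langle\pi_n(x)v_n,u\rangle$, and take the supremum over unit vectors $u$. This gives
$$\sup_{g\in K}\|\pi_n(g)\pi_n(\psi)v_n-\pi_n(\psi)v_n\|\le C\max_{s\in S}\|\pi_n(s)v_n-v_n\|.$$
The right side is bounded along the subsequence. Since $\operatorname{supp}\psi\subset Q_n$ for large $n$, this contradicts (6.1). ∎

Now let $(X,m)$ be a $G$-space. On the real space $L^2(X,m)$ put
$$\pi(g)f=f(g^{-1}\cdot),\qquad P_\mu f(x)=\int f(gx)\,d\mu(g).$$
Then $P_\mu$ is a positivity-preserving contraction, and $\mathcal E_\mu(f)=\langle(1-P_\mu)f,f\rangle$. If $\mu$ is symmetric, $P_\mu$ is self-adjoint. We recall the classical Dirichlet principle.

**Lemma 6.** *For every probability measure $\mu$ and every relatively compact open $A\subset X$,*
$$\inf\{\mathcal E_\mu(f):f\in L^2,\ f=1\text{ on }A\}\le\operatorname{Cap}_\mu(A),$$
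*with equality if $\mu$ is symmetric.*

*Proof.* Let $\tau$ and $\tau^+$ be the first times $k\ge0$ and $k\ge1$, respectively, at which $Z_kx\in A$. For $0<r<1$ put $f_r(x)=\mathbb E_x[r^\tau]$. Then $f_r=1$ on $A$. Also $0\le f_r\le\sum_kr^kP_\mu^k1_A$, so $f_r\in L^2$. By the Markov property,
$$(1-rP_\mu)f_r(x)=1_A(x)\big(1-\mathbb E_x[r^{\tau^+}]\big).$$
The integral $c_r$ of this function tends to $\operatorname{Cap}_\mu(A)$ as $r\uparrow1$.

For every $f\in L^2$ equal to $1$ on $A$, we have $\langle(1-rP_\mu)f_r,f\rangle=c_r$. Taking $f=f_r\ge0$ gives $\mathcal E_\mu(f_r)\le c_r$, which proves the inequality. If $\mu$ is symmetric, Cauchy–Schwarz for the positive operator $1-rP_\mu$ gives $c_r\le\langle(1-rP_\mu)f,f\rangle$. Letting $r\uparrow1$ proves equality. ∎

### Proof of Theorem B

Choose $K$ with $\int|g|_K^2\,d\nu<\infty$, and take $Q$ from Proposition 5. For any vector $w$ and any $g$ with $|g|_K<\infty$,
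$$\|\pi(g)w-w\|\le|g|_K\sup_{h\in K}\|\pi(h)w-w\|.$$
So there is $C\ge1$, independent of $X$, with the following property. Each $u\in L^2(X,m)$ has an average $w=\pi(\psi)u$, with $\psi$ a probability measure on $Q$, such that
$$\mathcal E_\nu(w)\le C\,\mathcal E_\mu(u),\qquad\|w\|\le\|u\|.\tag{6.2}$$

*Capacities.* If $u=1$ on $QA$, then $w=1$ on $A$, because $Q$ is symmetric. Lemma 6 and (6.2) give $\operatorname{Cap}_\nu(A)\le C\operatorname{Cap}_\mu(QA)$.

*Occupation times.* Put $t=1/n$ and
$$u=(1+t-P_\mu)^{-1}1_A=\sum_{k\ge0}(1+t)^{-k-1}P_\mu^k1_A\ge0,\qquad a=\langle u,1_A\rangle.$$
Then $a=t\|u\|^2+\mathcal E_\mu(u)$. Since $(1+1/n)^{n+1}\le4$, we have $\operatorname{Occ}_\mu(A,n)\le4a$.

Take $w$ as in (6.2). The operator $J=1+t-P_\nu$ is self-adjoint, positive and invertible, and $\langle Jw,w\rangle\le Ca$. For $g\in Q$ we have $A\subset g^{-1}QA$. Hence
$$\langle w,1_{QA}\rangle=\int\!\!\int_{g^{-1}QA}u\,dm\,d\psi(g)\ge a.$$
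By Cauchy–Schwarz, $a^2\le\langle Jw,w\rangle\langle J^{-1}1_{QA},1_{QA}\rangle$. Therefore
$$a\le C\sum_{k\ge0}(1+t)^{-k-1}b_k,\qquad\text{where }b_k=\langle P_\nu^k1_{QA},1_{QA}\rangle\ge0.$$

The terms with $k\le n$ sum to at most $\operatorname{Occ}_\nu(QA,n)$. By the spectral theorem, $b_k\le b_{2j}$ whenever $2j\le k$. Averaging over $0\le 2j\le n$ gives $b_k\le\frac2n\operatorname{Occ}_\nu(QA,n)$ for $k>n$. Since $\sum_{k\ge0}(1+t)^{-k-1}=n$, we get $a\le3C\operatorname{Occ}_\nu(QA,n)$. Thus
$$\operatorname{Occ}_\mu(A,n)\le12C\operatorname{Occ}_\nu(QA,n).\qquad∎$$

### Proof of Corollary C

$(1)\Rightarrow(2)$ follows from Theorem B.

$(2)\Rightarrow(3)$. Let $B$ be a compact neighbourhood of $e$. Choose a symmetric compactly supported $\nu$ whose density is bounded below on $B\cup KB$. For $g\in K$ and $b\in B$,
$$\|\pi(g)f-f\|\le\|\pi(b)f-f\|+\|\pi(gb)f-f\|.$$
Squaring and integrating over $b\in B$ gives $\sup_{g\in K}\|\pi(g)f-f\|^2\le C\,\mathcal E_\nu(f)$. Now apply Lemma 6.

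$(3)\Rightarrow(1)$. Let $(g_i)$ be dense in $G$, and let $(A_j)$ be increasing relatively compact open sets covering $X$. Choose $f_j\in L^2$ with $f_j=1$ on $A_j$ and $\|\pi(g_i)f_j-f_j\|\le1/j$ for $i\le j$. Choose $p_i>0$ with sum $1$, decreasing so fast that $\|f_j\|^2\sum_{i>j}p_i\to0$. The measure $\mu=\frac12\sum_ip_i(\delta_{g_i}+\delta_{g_i^{-1}})$ is symmetric and adapted, and
$$\mathcal E_\mu(f_j)\le\frac1{2j^2}+2\|f_j\|^2\sum_{i>j}p_i\longrightarrow0.$$
By Lemma 6, $\mu$ is recurrent on $X$.

*Brownian motion.* In the last assertion, $X$ is a complete Riemannian manifold with $G$-invariant volume. Brownian motion on $X$ is recurrent exactly when, for every relatively compact open $A$, there are $f\in C_c^\infty(X)$ equal to $1$ on $A$ with $\|\nabla f\|_2$ arbitrarily small [Gri]. This condition implies (3), since $\|\pi(g)f-f\|\le\operatorname{dist}(g,e)\|\nabla f\|_2$.

Conversely, assume (3). Fix a smooth probability density $\rho$ supported in a compact symmetric set $K$. Take $f$ from (3) for $K$, $KA$ and $\varepsilon$. Then $w=\pi(\rho)f$ is smooth, lies in $L^2$, and equals $1$ on $A$. Its derivatives along an orthonormal right-invariant frame have the form $\int\rho_i(g)\pi(g)f\,dg$. Here the $\rho_i$ are fixed smooth functions supported in $K$ with integral zero. Subtracting $f$ inside the integral gives $\|\nabla w\|_2=O(\varepsilon)$. By completeness, $w$ can be cut off to have compact support at an arbitrarily small cost in $\|\nabla w\|_2$. ∎

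## 7. Proof of Theorem A

Let $W$ be a compact symmetric neighbourhood of $e$, and let $H=\bigcup_nW^n$. This is an open subgroup of $G$. Let $\nu$ be a symmetric probability measure on $H$ with a continuous compactly supported density that is positive on $W$. We use two known facts about such measures.

- **(F1)** If $m_G(W^n)\asymp n^d$, then $\nu^k(K')=O(k^{-d/2})$ for every compact $K'$ ([VSC, Ch. VII], [HS]).
- **(F2)** If $\nu$ is recurrent, then $H$ has at most quadratic growth. This is the spread out, or Harris recurrent, case of the conjecture ([GR, §4], based on [GKR] and [VSC]).

**The upper bounds.** Let $\mu$ be adapted, and let $K\ni e$ be compact. Apply Theorem B to $(X,m)=(G,m_G)$ and $A=KB$, where $B$ is a nonempty relatively compact open set. Note that
$$\operatorname{Occ}_\mu(A,n)=\sum_{k=0}^n\int m_G(A\cap g^{-1}A)\,d\mu^k(g).$$
For $g\in K$ we have $B\subset A\cap g^{-1}A$. On the other hand, $QA\cap g^{-1}QA$ is empty unless $g$ lies in the compact set $K'=\overline{QA(QA)^{-1}}$. Consequently
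$$m_G(B)\sum_{k=0}^n\mu^k(K)\le\operatorname{Occ}_\mu(A,n)\le C\operatorname{Occ}_\nu(QA,n)\le C\,m_G(QA)\sum_{k=0}^n\nu^k(K').\tag{7.1}$$

If $d(G)\in\{1,2\}$, choose $W$ with $m_G(W^n)\asymp n^{d(G)}$. Then (F1) and (7.1) give the bounds $O(\sqrt n)$ and $O(\log n)$.

If $d(G)>2$, choose $W$ such that $H$ does not have at most quadratic growth. By (F2), the right side of (7.1) is bounded in $n$. So $\mu$ is not recurrent. Hence every recurrent group has at most quadratic growth.

**The converse.** This direction is known ([Ra], [GR]); we include a short proof. Assume $d(G)\le2$. We check condition (3) of Corollary C for $X=G$. Choose $W\supset K\cup A$, and put
$$h_n=\sum_{j=1}^n\frac1j,\qquad f=\frac1{h_n}\sum_{j=1}^n\frac1j\,1_{W^j}.$$
Then $f=1$ on $A$. For $g\in W$, the set $gW^j\,\triangle\,W^j$ lies in the shell $W^{j+1}\setminus W^{j-1}$. Each point lies in at most two of these shells. Thus
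$$\|\pi(g)f-f\|^2\le\frac2{h_n^2}\sum_{j=1}^n\frac{m_G(W^{j+1}\setminus W^{j-1})}{j^2}=O\Big(\frac1{\log n}\Big),$$
because by quadratic growth each dyadic block of indices contributes $O(1)$ to the sum.

By Corollary C, some adapted $\mu$ is recurrent on $X=G$. Fix a nonempty relatively compact open set $A$. By the strong Markov property and the invariance of $m_G$, the walk from almost every $x\in A$ returns to $A$ infinitely often, almost surely. Hence $\sum_k\mu^k(AA^{-1})=\infty$, and $\mu$ is recurrent. ∎
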